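\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1:}}
\newcommand{\step}[1]{\smallskip\textit{#1 step:}}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemme}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmq}{Remark}[section]

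\title{Small-time local exact controllability of 3D gravity-capillary water waves from an arbitrary open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\hrule
\begin{abstract}
We study three-dimensional periodic water waves with surface tension, controlled by a pressure applied on an open subset $\omega$ of $\T^2$. Zhu proved local exact controllability around rest when every straight line meets $\omega$, and showed that this geometric control condition is necessary for the linearized system in infinite depth. We prove that the nonlinear system does not need it. Sufficiently regular small states can be joined exactly, from any nonempty open set, in arbitrary time and with arbitrarily small pressures. The proof uses the return method: a small trajectory from rest to rest curves the free surface so that the trapped rays are deflected into $\omega$. We also prove that, when a closed line avoids $\overline\omega$, the cost cannot be linear in the data.
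\end{abstract}
\hrule

\section{Introduction}

\subsection{Main results}

Let $\T^2=(\R/2\pi\Z)^2$. An incompressible, inviscid and irrotational fluid fills the region $\{(x,y)\in\T^2\times\R\,;\,-h<y<\eta(t,x)\}$. The depth $h\in(0,+\infty]$, the gravity $g\geq0$ and the surface tension $\kappa>0$ are fixed. Let $\psi$ be the trace of the velocity potential on the surface and $-u$ the external pressure. The equations of motion are
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\partial_t\eta=G(\eta)\psi,\\
&\partial_t\psi=\Pi\Big(-g\eta+\kappa\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\frac{|\nabla\psi|^2}2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}+u\Big).
\end{aligned}
\right.
\end{equation}
Here $G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla\phi)|_{y=\eta}$, where $\phi$ is the harmonic extension of $\psi$ with finite energy and no flux through the bottom. The operator $\Pi$ subtracts the mean value. It fixes the additive constant in $\psi$, which has no physical meaning. The mean of $\eta$ is conserved, and we take it to be zero.

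The state is $U=(\eta,\psi)$ and the control $u$ is real valued. We denote by $X^s$ the space of pairs of real functions with zero mean such that
\[
\|(\eta,\psi)\|_s^2:=\big\||D|^{s+1}\eta\big\|_{L^2}^2+\big\||D|^{s+\frac12}\psi\big\|_{L^2}^2<+\infty,
\]
and we set $X^\infty=\bigcap_sX^s$. The scalar product of $L^2(\T^2)$ is $\lag\cdot,\cdot\rag$.

\begin{theo}\label{main}
Let $\omega\subset\T^2$ be a nonempty open set and let $T>0$. For every integer $m\geq3$ and every $\varepsilon_*>0$, there exist $s\geq m$ and $\delta>0$ with the following property. For all $U_0,U_f\in X^s$ with $\|U_0\|_s+\|U_f\|_s<\delta$, there exist a control $u\in C^0([0,T],H^m)$, compactly supported in $(0,T)\times\omega$, and a solution $U\in C^1([0,T],X^m)$ of (\ref{ww}) such that
\[
U(0)=U_0,\qquad U(T)=U_f,\qquad\sup_{t\in[0,T]}\big(\|U(t)\|_m+\|u(t)\|_{H^m}\big)<\varepsilon_*.
\]
If $U_0,U_f\in X^\infty$, then $u\in C^0([0,T],C^\infty)$ and $U\in C^1([0,T],X^\infty)$.
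\end{theo}

\begin{rmq}
The set $\omega$ may be an arbitrarily small disc. The theorem of Zhu \cite{Zhu} requires that every straight line of $\T^2$ meet $\omega$. Under that assumption it gives two things that Theorem~\ref{main} does not: controls as regular as the data, and a cost that is linear in the data.
\end{rmq}

The second of these properties is false in our setting.

\begin{theo}\label{neg}
Assume that a closed straight line of $\T^2$ does not meet $\overline\omega$. Let $T>0$, $s\geq3$, $\beta>\frac12$ and $C_*>0$. There exist states $U_0\in X^\infty$, arbitrarily small in $X^s$, for which no solution of (\ref{ww}) with $u$ supported in $[0,T]\times\omega$ satisfies
\[
U(0)=U_0,\qquad U(T)=0,\qquad\sup_{t\in[0,T]}\big(\|U(t)\|_3+\|u(t)\|_{L^2}\big)\leq C_*\|U_0\|_s^\beta.
\]
\end{theo}

\subsection{Heuristic}

Let $\nu(k)=\big((g+\kappa|k|^2)|k|\tanh(h|k|)\big)^{1/2}$. With $z_\pm=\psi\pm i\nu(D)G(0)^{-1}\eta$, the linearization of (\ref{ww}) at rest reads
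\begin{equation}\label{lin0}
\partial_tz_\pm=\pm i\nu(D)z_\pm+\Pi u.
\end{equation}
High frequencies travel along straight lines, with a speed of order $|k|^{1/2}$. A wave packet carried by a closed line that avoids $\overline\omega$ is almost insensitive to the control, so the linear test fails.

We use the idea by which Morancey \cite{Mor} controlled several Schr\"odinger equations with one field. There, the linear test fails because of an exact degeneracy of the unperturbed system, and a reference trajectory of arbitrarily small size removes the degeneracy. His reference control has three parts. It vanishes on a first interval, where the unperturbed linear system can be used. It then imposes a nondegeneracy condition at prescribed times. Finally, it brings the state back by means of a moment problem.

Here the degeneracy is that closed geodesics of a flat torus come in families of equal length. Around a surface $\eta$, rays are the geodesics of the graph of $\eta$. If $\eta=\varepsilon\eta_*$, a ray close to a closed line feels an averaged transverse force of order $\varepsilon^2$. We choose $\eta_*$ so that this force does not vanish on any line that avoids $\omega$. Every ray then reaches $\omega$. It may have to travel very far, but the speed of high frequencies is unbounded, so it is enough that the surface have this shape at one instant.

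The main difficulty is to come back exactly to rest, since infinitely many directions are badly controlled there. We show that the frequency $k$ of (\ref{lin0}) can be controlled from any open set at a cost $\exp(C|k|^{3/4})$, and that (\ref{ww}) propagates enough Gevrey regularity to pay this cost.

\subsection{Structure of the article}

Section~\ref{S2} contains the estimates on the linearized system and the Cauchy theory. The reference trajectory is built in Section~\ref{S3}. Theorem~\ref{main} is proved in Section~\ref{S4} and Theorem~\ref{neg} in Section~\ref{S5}. The appendices treat the moment problem and the inverse mapping theorem.

\subsection{A review of previous results}

Reid \cite{Reid} studied the control of linear gravity-capillary waves. For the nonlinear system, Alazard, Baldi and Han-Kwan \cite{ABH} proved local exact controllability in arbitrary time for two-dimensional flows. This was recently extended to variable bottoms and to constant vorticity by Haus and Pasquali \cite{HP}, and to hydroelastic waves by Wan and Yang \cite{WY}. In these works the surface is a curve, so every ray meets $\omega$. For stabilization and damping, see \cite{Ala,AMW,DZ}.

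The closest result is that of Zhu \cite{Zhu}, who treated every dimension under the geometric control condition. He also proved that this condition is necessary for (\ref{lin0}) on $\T^2$ when $h=\infty$, and regarded it for this reason as natural for the nonlinear system. We know of no earlier exact controllability result for (\ref{ww}) without it.

The return method is due to Coron, see \cite[Chapter 6]{Cor}. He applied it to a tank of shallow water in \cite{Cor02}. Several other ingredients adapt known ideas. The effect of an averaged perturbation on concentration along closed geodesics was studied for Schr\"odinger operators by Maci\`a and Rivi\`ere \cite{MR}. Our moment problem is a quantitative instance of Kahane's theory \cite{Kah}, and the iteration on shrinking time intervals is in the spirit of Lebeau and Robbiano \cite{LR}. Time derivatives were used in energy estimates with surface tension by Rousset and Tzvetkov \cite{RT}. Smoothing effects obtained from escape functions and from a damping of positive order appear in Doi \cite{Doi} and Aloui \cite{Alo}. The form of the linearized system and its use in a Nash--Moser scheme come from Lannes \cite{Lan05}.

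\section{Well posedness}\label{S2}

\subsection{The Dirichlet--Neumann operator}

Set $J=(1+|\nabla\eta|^2)^{1/2}$ and
\[
B=J^{-2}(G(\eta)\psi+\nabla\eta\cdot\nabla\psi),\qquad V=\nabla\psi-B\nabla\eta,\qquad|\xi|_\eta^2=|\xi|^2-J^{-2}(\nabla\eta\cdot\xi)^2.
\]
Thus $|\xi|_\eta$ is the length of the covector $\xi$ for the metric of the graph of $\eta$. We use the following classical facts, for small $\eta$; see \cite{Lan05}, \cite[Chapter 3 and Appendix A]{Lan13} and, for the periodic setting, \cite{AM,BMV}.
\begin{itemize}
\item[(G1)] $G(\eta)$ is symmetric, vanishes on constants, and $G(0)=|D|\tanh(h|D|)$. For $\sigma\in\frac72+\N$, the map $\eta\mapsto G(\eta)$ is analytic from a neighbourhood of $0$ in $H^\sigma$ to $\mathcal L(H^\sigma,H^{\sigma-1})$. By duality and interpolation it is then analytic with values in $\mathcal L(H^s,H^{s-1})$ for $1-\sigma\leq s\leq\sigma$.
\item[(G2)] The derivative of $G(\eta)\psi$ with respect to $\eta$, in the direction $\zeta$, is $-G(\eta)(B\zeta)-\dv(V\zeta)$.
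\item[(G3)] For smooth $\eta$, $G(\eta)$ is a classical pseudodifferential operator with principal symbol $\gamma=J|\xi|_\eta$. Each of its seminorms is bounded in terms of finitely many derivatives of $\eta$.
\end{itemize}
We write (\ref{ww}) as
\[
\partial_tU=\XX(U)+(0,\Pi u),\qquad\XX(U)=A_0U+\QQ(U),
\]
where $A_0=\md\XX(0)$. The operator $A_0$ is an isomorphism from $X^{s+3/2}$ to $X^s$, and the group $e^{tA_0}$ is bounded on every $X^s$. By (G1) with $\sigma=\frac72$,
\begin{equation}\label{series}
\QQ(U)=\sum_{j\geq2}\QQ_j(U,\dots,U)\quad\text{for $\|U\|_3$ small},
\end{equation}
where $\QQ_j:(X^3)^j\to X^{3/2}$ is $j$-linear, has norm at most $C^j$, and commutes with translations. Differentiating in $x$, we see that $\XX$ is also smooth from $X^{n+3}$ to $X^{n+3/2}$ on this set, for every $n\in\N$.

\subsection{The linearized system}

For $U\in C^1([0,T],X^\infty)$, let $|U|_n=\sup_t(\|U(t)\|_n+\|\partial_tU(t)\|_n)$. We call $U$ \emph{admissible} if $|U|_{10}$ is smaller than a fixed small constant. It need not solve (\ref{ww}). Define
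\[
a=g+\partial_tB+V\cdot\nabla B,\qquad K\zeta=-\kappa\dv\big(J^{-1}\nabla\zeta-J^{-3}(\nabla\eta\cdot\nabla\zeta)\nabla\eta\big).
\]
The principal symbol of $K$ is $\ell=\kappa J^{-1}|\xi|_\eta^2$, so that $\gamma\ell=\kappa|\xi|_\eta^3$. Let $\TT(\zeta,\varphi)=(\zeta,\Pi(\varphi-B\zeta))$. We linearize (\ref{ww}) with (G2) and subtract $B$ times the first equation from the second. This gives
\begin{equation}\label{good}
\TT\big(\partial_t-\md\XX(U)\big)=(\partial_t-A)\TT,
\end{equation}
where, with $G=G(\eta)$,
\[
A(\zeta,\varphi)=L(\zeta,\varphi)-\big(\dv(V\zeta),\,\Pi(V\cdot\nabla\varphi+a\zeta)\big),\qquad L(\zeta,\varphi)=(G\varphi,-K\zeta).
\]
Given a real function $\chi\in C^\infty([0,T]\times\T^2)$, possibly zero, we also consider the damped operator
\[
A_\chi(\zeta,\varphi)=A(\zeta,\varphi)-\big(0,\Pi\chi|D|^{1/2}\chi\varphi\big).
\]

\noindent\textbf{Convention.} The letter $r$ denotes a large integer, which may be increased finitely many times and never depends on the indices $n,s$. Given a positive multiple $n$ of $3$, we set
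\[
\Theta=(1+|U|_{n+r})^{1/n},\qquad\tn Z_s=\|(\Theta+|D|)^sZ\|_0\simeq\|Z\|_s+\Theta^s\|Z\|_0.
\]
These norms form an interpolation scale. Constants may depend on $n$, $T$, $\chi$ and on a bound for $|U|_r$, but not on $\Theta$. Since $\Theta^s\leq1+|U|_{n+r}$ for $s\leq n$, estimates in these norms give the tame estimates required in Appendix~\ref{AppB}.

\smallskip
Let $c=(U(t),\partial_tU(t),\chi(t))$. We say that an operator $M(c)$ is \emph{of class $m$} if it has two properties. First, it is a smooth function of $c$, taken in a fixed Sobolev space, with values in $\mathcal L(X^m,X^0)$ and with derivatives bounded on bounded admissible sets. Second, it commutes with simultaneous translations of $c$ and of its argument.

\begin{lemme}\label{tame}
Let $m\geq0$. If $M$ is of class $m+1$ and $\|MZ\|_0\leq C\|Z\|_m$, then $\tn{MZ}_s\leq C\tn Z_{s+m}$ for $0\leq s\leq n$.
\end{lemme}

\pf{Lemma~\ref{tame}} Let $|\beta|=n$. By translation invariance, $\partial^\beta(MZ)-M\partial^\beta Z$ is a sum of terms $\md^jM(c)[\partial^{\beta_1}c,\dots,\partial^{\beta_j}c]\partial^{\beta_0}Z$, where $j\geq1$, $|\beta_i|\geq1$ for $i\geq1$, and $\beta_0+\dots+\beta_j=\beta$. By interpolation, $|U|_{i+r}\leq C\Theta^i$ for $i\leq n$. Hence, for $r$ large, the norm of $\partial^{\beta_i}c$ is at most $C\Theta^{|\beta_i|-1}$. Each term is therefore bounded in $X^0$ by
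\[
C\Theta^{n-|\beta_0|-1}\|Z\|_{|\beta_0|+m+1}\leq C\tn Z_{n+m}.
\]
This proves the case $s=n$. The other cases follow by interpolation with $s=0$.\fin

The lemma applies to $\TT^{\pm1}$ with $m=0$ and to $\md\XX(U)$ with $m=\frac32$. Let
\[
\PP=-L^2=\mathrm{diag}(GK,KG).
\]
By (G1), $\PP$ is an isomorphism from $X^3$ to $X^0$ for admissible $U$. We apply the lemma to $\PP$ with $m=3$ and to $|D|^3\PP^{-1}$ with $m=0$. By induction on $j$,
\begin{equation}\label{equiv}
\tn Z_{3j+\sigma}\simeq\sum_{i=0}^j\Theta^{3(j-i)}\tn{\PP^iZ}_\sigma\qquad\text{for }\sigma\geq0,\ 3j+\sigma\leq n.
\end{equation}
The commutator $[\partial_t-A_\chi,\PP]$ is of class $4$. It is bounded from $X^3$ to $X^0$: indeed $L$ commutes with $\PP$, the term containing $a$ is bounded on each $X^s$, and the remaining terms are diagonal, so that (G3) gains one derivative. The lemma gives
\begin{equation}\label{comm}
\big\|[\partial_t-A_\chi,\PP^i]Z\big\|_0\leq C\tn Z_{3i}\qquad\text{for }3i\leq n.
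\end{equation}

\begin{prop}\label{linear}
Let $U$ be admissible. The smooth solutions $W=(\zeta,\varphi)$ of $\partial_tW=A_\chi W+F$ satisfy
\begin{equation}\label{energy}
\sup_t\|W\|_0^2+\int_0^T\|\chi\varphi\|_{H^{3/4}}^2\,\md t\leq C\Big(\|W(0)\|_0^2+\int_0^T\|F\|_0^2\,\md t\Big).
\end{equation}
The equation has a propagator $S_\chi(t,t')$, defined for $t\geq t'$, and
\begin{equation}\label{propag}
\tn{S_\chi(t,t')Z}_s\leq C\tn Z_s\qquad\text{for }0\leq s\leq n.
\end{equation}
For $\chi=0$ it is denoted by $S(t,t')$, and this holds for all $t,t'\in[0,T]$.
\end{prop}

\pf{Proposition~\ref{linear}} The energy $E=\lag K\zeta,\zeta\rag+\lag G\varphi,\varphi\rag$ is equivalent to $\|W\|_0^2$, and $L$ is skew-symmetric for it. The symmetric parts of $K\dv(V\cdot)$ and of $G\,V\cdot\nabla$ have orders $2$ and $1$, as do $\partial_tK$ and $\partial_tG$. Since $[G,\chi]$ has order $0$, G\aa rding's inequality gives
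\[
\lag G\varphi,\chi|D|^{1/2}\chi\varphi\rag\geq c\|\chi\varphi\|_{H^{3/4}}^2-C\|\varphi\|_{H^{1/2}}^2.
\]
Thus $E'+c\|\chi\varphi\|_{H^{3/4}}^2\leq C(E+\|F\|_0^2)$, which proves (\ref{energy}).

For $F=0$, we apply this differential inequality to each $\Theta^{n-3i}\PP^iW$, $3i\leq n$. By (\ref{equiv}), (\ref{comm}) and Gronwall's lemma we get (\ref{propag}) for $s=n$, and then for $0\leq s\leq n$ by interpolation. For existence, add the term $-\epsilon\PP W$. The equation becomes parabolic, and the estimates are uniform in $\epsilon$ because $\PP$ is nonnegative for $E$. We then let $\epsilon\to0$. When $\chi=0$, the argument also works backward in time.\fin

\subsection{The nonlinear system}

\begin{prop}\label{cauchy}
For all $n\in\N$ and $\epsilon>0$, there exist $s$ and $\delta>0$ such that, if $u\in C^0([0,T],C^\infty)$ and $\sup_t\|u\|_{H^s}<\delta$, then (\ref{ww}) has an admissible solution with $U(0)=0$ and $|U|_n<\epsilon$. Two admissible solutions that have the same control on an interval, and coincide at one of its points, coincide on that interval.
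\end{prop}

\pf{Proposition~\ref{cauchy}} We apply Proposition~\ref{NM} at $0$ to the map $U\mapsto(\partial_tU-\XX(U),U(0))$, from $C^1([0,T],X^\infty)$ to $C^0([0,T],X^\infty)\times X^\infty$. The smoothing operators are Fourier truncations in $x$. The tame bound on the map follows from $\partial_{x_i}\XX(U)=\md\XX(U)\partial_{x_i}U$ and Lemma~\ref{tame}. The bounds (\ref{NM2}) follow from (\ref{series}). The right inverse is given by (\ref{good}), (\ref{propag}) and Duhamel's formula, its time derivative being read from the equation.

The difference $Y$ of two solutions solves the equation linearized at one of them, with a source bounded in $X^0$ by $C\|Y\|_3^2\leq C\|Y\|_6\|Y\|_0$. Gronwall's lemma gives $Y=0$.\fin

If $u$ is smooth in $(t,x)$, the equation shows that $U$ is smooth too.

\section{Construction of the reference trajectory}\label{S3}

Fix an open disc $\omega'$ with $\overline{\omega'}\subset\omega$. Geodesics of a graph are identified with their projections on $\T^2$.

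\begin{theo}\label{ref}
For every small $\varepsilon>0$, there is a smooth solution $U_{ref}=(\eta_{ref},\psi_{ref})$ of (\ref{ww}) on $[0,T]$, with control $u_{ref}\in C^\infty_c((0,T)\times\omega)$, such that
\begin{itemize}
\item[(i)] $U_{ref}=0$ on $[0,\frac T4]\cup[\frac{3T}4,T]$;
\item[(ii)] every complete geodesic of the graph of $\eta_{ref}(\frac T2)$ meets $\omega'$;
\item[(iii)] for every $n$, $|U_{ref}|_n+\sup_t\|u_{ref}\|_{H^n}\to0$ as $\varepsilon\to0$.
\end{itemize}
\end{theo}

\subsection{A surface without trapped rays}

\begin{prop}\label{geo}
There is a real trigonometric polynomial $\eta_*$, with zero mean, with the following property. If the smooth functions $\eta_\varepsilon$ satisfy $\eta_\varepsilon=\varepsilon\eta_*+o(\varepsilon)$ in $C^2$, then for small $\varepsilon>0$ every complete geodesic of the graph of $\eta_\varepsilon$ meets $\omega'$.
\end{prop}

\pf{Proposition~\ref{geo}} Let $\omega''$ be an open disc with $\overline{\omega''}\subset\omega'$. For a primitive vector $k\in\Z^2$, the closed lines of direction $k$ are the fibres of the map $x\mapsto k^\perp\cdot x\in\R/2\pi\Z$. Let $I_k$ be the image of $\omega''$ under this map. It is the whole circle when $|k|$ is large. Let $\pm k_1,\dots,\pm k_M$ be the primitive vectors for which it is not. Lines of irrational slope are dense, so every line avoiding $\omega''$ is parallel to some $k_i$.

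\step{First} choice of $\eta_*$.

Choose positive trigonometric polynomials $a_i$ of one variable such that $a_i'>0$ outside the open arc $I_{k_i}$. Choose $p\in\Z^2$ with all the $|p\cdot k_i|$ very large, and set
\[
\eta_*(x)=\sum_{j=1}^Ma_j(k_j^\perp\cdot x)\cos(j\,p\cdot x).
\]
We expand $(k_i\cdot\nabla\eta_*)^2$ and average it along the lines of direction $k_i$. Only the frequencies orthogonal to $k_i$ survive. By the choice of $p$, all terms containing a factor $e^{il\,p\cdot x}$ with $l\neq0$ disappear. There remains, for each $j$, a function of $k_j^\perp\cdot x$. Its average is constant if $j\neq i$, because $k_j^\perp\cdot k_i\neq0$. Therefore
\begin{equation}\label{average}
\frac1{2\pi}\int_0^{2\pi}(k_i\cdot\nabla\eta_*)^2(x+\sigma k_i)\,\md\sigma=c_i\,a_i(k_i^\perp\cdot x)^2+c_i',\qquad c_i>0.
\end{equation}

\step{Second} deflection of the geodesics.

Assume that, along a sequence $\varepsilon\to0$, there are unit speed geodesics $x_\varepsilon:\R\to\T^2$ avoiding $\omega'$. They satisfy
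\begin{equation}\label{geod}
\ddot x_\varepsilon=-\frac{\nabla^2\eta_\varepsilon(\dot x_\varepsilon,\dot x_\varepsilon)}{1+|\nabla\eta_\varepsilon|^2}\,\nabla\eta_\varepsilon=O(\varepsilon^2).
\end{equation}
Every limit of curves $x_\varepsilon(s_\varepsilon+\cdot)$ is a straight line avoiding $\omega'$. So $\dot x_\varepsilon$ is uniformly close to the finite set $\{\pm k_i/|k_i|\}$. By continuity, after extraction, $\dot x_\varepsilon\to e=\pm k_i/|k_i|$ uniformly on $\R$, for one index $i$.

Let $l=2\pi|k_i|$. Then $x_\varepsilon(s+\sigma)=x_\varepsilon(s)+\sigma e+o(1)$, uniformly for $s\in\R$ and $\sigma\in[0,l]$. Hence, for small $\varepsilon$, $k_i^\perp\cdot x_\varepsilon(s)$ never belongs to $I_{k_i}$. By (\ref{geod}) and an integration by parts along the closed line,
\begin{align*}
k_i^\perp\cdot\big(\dot x_\varepsilon(s+l)-\dot x_\varepsilon(s)\big)
&=-\varepsilon^2\int_0^l\big(\partial_e^2\eta_*\;k_i^\perp\cdot\nabla\eta_*\big)(x_\varepsilon(s)+\sigma e)\,\md\sigma+o(\varepsilon^2)\\
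&=\frac{\varepsilon^2}2\int_0^lk_i^\perp\cdot\nabla\big[(\partial_e\eta_*)^2\big](x_\varepsilon(s)+\sigma e)\,\md\sigma+o(\varepsilon^2),
\end{align*}
uniformly in $s$. By (\ref{average}) and the choice of $a_i$, this is at least $c\varepsilon^2$ for all $s$, with $c>0$. Thus $\dot x_\varepsilon$ is unbounded, a contradiction.\fin

\subsection{Propagation of Gevrey regularity}

Fix $c_0\in(0,1]$ such that $c_0\nu(k)^{2/3}\leq|k|$ for all $k\in\Z^2$. For $p=(\vartheta,k)\in\R\times\Z^2$, let $[p]=\max(|k|,c_0|\vartheta|^{2/3})$. The function $[p]^\alpha$ is subadditive for $0<\alpha\leq1$. We measure controls and states by
\[
\NN_\alpha(u)=\sum_k\int_\R e^{[(\vartheta,k)]^\alpha}|\hat u(\vartheta,k)|\,\md\vartheta,\qquad\|Z\|_{(\alpha)}=\sum_ke^{|k|^\alpha}\|Z_k\|_3.
\]
Here $\hat u(\vartheta,k)=\iint ue^{-i(\vartheta t+k\cdot x)}\md x\,\md t$, and $Z_k$ is the term of frequency $k$ in the Fourier series of $Z$. Since $\QQ_j(Z_{k_1},\dots,Z_{k_j})$ has frequency $k_1+\dots+k_j$, (\ref{series}) gives
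\begin{equation}\label{wiener}
\sum_ke^{|k|^\alpha}\|\QQ(Z)_k\|_{3/2}\leq C\|Z\|_{(\alpha)}^2\qquad\text{for $\|Z\|_{(\alpha)}$ small},
\end{equation}
uniformly in $\alpha$.

\begin{prop}\label{gevrey}
There exist $c_1,C,\lambda>0$ such that the following holds for all $\alpha\in[\frac45,\frac9{10}]$. If $u$ is compactly supported in $(0,T)\times\T^2$ and $\NN_\alpha(u)\leq c_1$, the solution of (\ref{ww}) with $U(0)=0$ satisfies
\[
\|U_k(t)\|_3\leq C\NN_\alpha(u)\,e^{-|k|^\alpha/\lambda}\qquad\text{for }k\in\Z^2,\ t\in[0,T].
\]
\end{prop}

\pf{Proposition~\ref{gevrey}} Let $\delta=\NN_\alpha(u)$. If $c_1$ is small, Proposition~\ref{cauchy} gives a smooth solution, which vanishes near $t=0$. By (\ref{good}) and (\ref{propag}), the propagator of $\partial_t-\md\XX(U)$ is bounded on $X^{3/2}$ by a fixed constant. We estimate the time derivatives with this propagator, and the space derivatives by ellipticity.

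\step{First} the weights.

Let $\partial$ be one of $\partial_{x_1},\partial_{x_2}$, and let $\varsigma=\frac3{2\alpha}\geq\frac32$. For $b=(j,m)\in\N^2$ set $D^b=\partial_t^j\partial^m$, $n_b=j+\frac23m$ and
\[
w_b(t)=(\rho e^{-t})^{n_b}\,\mu^m\,n_b^{-\varsigma n_b},\qquad w_j:=w_{(j,0)},\qquad w_0=1.
\]
The constants $\mu,\rho\in(0,1)$ are chosen below. We need three inequalities. The first is
\begin{equation}\label{w1}
\binom{b+b'}{b}w_{b+b'}\leq w_bw_{b'}.
\end{equation}
It follows from $\binom{b+b'}{b}x^{|b|}(1-x)^{|b'|}\leq1$ with $x=n_b/n_{b+b'}$, because $|b|\leq\varsigma n_b$. The second is
\begin{equation}\label{w2}
\binom jiw_j\leq\frac C\rho\,l\,w_iw_l\qquad\text{for }1\leq i\leq j,\ l=j-i+1.
\end{equation}
Indeed $il\geq j$, so Stirling's formula gives $i^il^l/j^j\leq C\,i!\,l!/j!$. Moreover $i!\,l!/j!\leq1$ and $\binom ji\,i!\,l!/j!=l$. The third is
\begin{equation}\label{w3}
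w_{(j,1)}\leq C\mu\,w_j^{1/3}w_{j+1}^{2/3},\qquad w_{(j,m)}\leq C\mu\,\big(w_{(j+1,m-1)}w_{(j+1,m-2)}\big)^{1/2}\quad(m\geq2),
\end{equation}
with an absolute constant. It holds because $n\log n$ differs from its chord by a bounded amount on intervals of $[0,\infty)$ of length at most $1$.

The definition of $\NN_\alpha$ gives $\|D^bu\|_{H^2}+\|\partial_tD^bu\|_{H^2}\leq C^{n_b+1}n_b^{\varsigma n_b}\delta$. We fix $\rho$ so small that
\begin{equation}\label{usum}
\sum_b(1+j)\,w_b\big(\|D^bu\|_{H^2}+\|\partial_tD^bu\|_{H^2}\big)\leq C\delta.
\end{equation}
For an integer $N$, define the following functions of $t$:
\begin{align*}
\Sigma&=\sum_{j+m\leq N}w_b\|D^bU\|_3,&E&=\sum_{j\leq N}w_j\|\partial_t^{j+1}U\|_{3/2},\\
\Sigma_1&=\sum_{j\leq N}j\,w_j\|\partial_t^jU\|_3,&E_1&=\sum_{j\leq N}j\,w_j\|\partial_t^{j+1}U\|_{3/2}.
\end{align*}
We work on an interval $[0,t]$ on which $\Sigma\leq c_2$, for a small constant $c_2$. All constants are independent of $N$ and $\alpha$. By (\ref{series}), (\ref{w1}) and Leibniz' rule,
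\begin{equation}\label{major}
\begin{gathered}
\sum_{j+m\leq N}w_b\|D^b\QQ(U)\|_{3/2}\leq C\Sigma^2,\qquad\sum_{j\leq N}j\,w_j\|\partial_t^j\QQ(U)\|_{3/2}\leq C\Sigma\Sigma_1,\\
\sum_{i\leq N}w_i\big\|\partial_t^i\,\md\QQ(U)\big\|_{\mathcal L(X^3,X^{3/2})}\leq C\Sigma.
\end{gathered}
\end{equation}

\step{Second} space derivatives.

The identity $A_0U=\partial_tU-\QQ(U)-(0,\Pi u)$ gives
\begin{equation}\label{ell}
\|D^bU\|_3\leq C\big(\|\partial_tD^bU\|_{3/2}+\|D^b\QQ(U)\|_{3/2}+\|D^bu\|_{H^2}\big).
\end{equation}
For $Y=\partial_t^{j+1}U$ we have
\[
\|\partial Y\|_{3/2}\leq\|Y\|_{3/2}^{1/3}\|Y\|_3^{2/3},\qquad\|\partial^mY\|_{3/2}\leq\|\partial^{m-1}Y\|_3^{1/2}\|\partial^{m-2}Y\|_3^{1/2}\quad(m\geq2).
\]
When $j+m\leq N$, all the norms on the right appear in $E$ or in $\Sigma$. With (\ref{w3}), this yields
\[
\sum_{j+m\leq N}w_b\|\partial_tD^bU\|_{3/2}\leq E+C\mu(E+\Sigma).
\]
We sum (\ref{ell}) with the weights $w_b$, and then, for $m=0$, with the weights $jw_j$. We use (\ref{usum}) and (\ref{major}), and take $\mu$ and $c_2$ small. This gives
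\begin{equation}\label{SE}
\Sigma\leq C(E+\delta),\qquad\Sigma_1\leq C(E_1+\delta).
\end{equation}

\step{Third} time derivatives.

The function $\partial_t^{j+1}U$ vanishes at $t=0$ and solves the linearized equation with source
\[
F_j=\sum_{i=1}^j\binom ji\big(\partial_t^i\,\md\QQ(U)\big)\partial_t^{j-i+1}U+(0,\Pi\partial_t^{j+1}u).
\]
Hence $\|\partial_t^{j+1}U(t)\|_{3/2}\leq C\int_0^t\|F_j\|_{3/2}$. Since $w_j(t)+\int_{t'}^tj\,w_j=w_j(t')$, Fubini's theorem gives
\[
E(t)+\int_0^tE_1\leq C\int_0^t\sum_{j\leq N}w_j\|F_j\|_{3/2}\leq C\int_0^t(\Sigma\Sigma_1+\delta),
\]
where we used (\ref{w2}), (\ref{usum}) and (\ref{major}). By (\ref{SE}), if $c_2$ is small, we obtain $E\leq C\delta$ and then $\Sigma\leq C\delta$. Now $\Sigma$ is continuous and $\Sigma(0)=0$. So if $Cc_1<c_2$, this bound holds on all of $[0,T]$.

As $N$ is arbitrary, $\|\partial^mU(t)\|_3\leq C^{m+1}m^{m/\alpha}\delta$ for all $m$ and for both choices of $\partial$. Optimizing in $m$ gives the result.\fin

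\subsection{Proof of Theorem~\ref{ref}}

By (\ref{lin0}), steering the linear system amounts to prescribing the numbers $\hat u(\pm\nu(k),k)$. Proposition~\ref{moment} thus has the following consequence. Let $\frac45\leq\alpha'<\alpha\leq\frac9{10}$. On any time interval of length $\tau\leq1$, system (\ref{lin0}) can be steered from $Z$ to $0$, or from $0$ to $Z$, by a smooth real control such that
\begin{equation}\label{cost}
\NN_{\alpha'}(u)\leq\exp\big(C(\tau(\alpha-\alpha'))^{-40}\big)\|Z\|_{(\alpha)}.
\end{equation}
This control is supported in the interior of the interval and in a fixed compact subset of $\omega$.

\step{First} construction on $(0,\frac T2)$.

Let $v$ be supported in $(\frac T4,\frac T2)\times\omega$, with $\NN_{7/8}(v)<\infty$, and steer (\ref{lin0}) from $0$ to $(\eta_*,0)$ at time $\frac T2$. Let $U$ be the solution of (\ref{ww}) starting from rest with control $\varepsilon v$, and let $\alpha_0=\frac{17}{20}<\frac78$. By Proposition~\ref{gevrey}, $\|U(t)\|_{(\alpha_0)}\leq C_0\varepsilon$. Duhamel's formula and (\ref{wiener}) give
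\[
U(\tfrac T2)=(\varepsilon\eta_*,0)+O(\varepsilon^2)\quad\text{in every }X^s.
\]
By Proposition~\ref{geo}, property (ii) holds for small $\varepsilon$.

\step{Second} construction on $(\frac T2,\frac{3T}4)$.

For $j\in\N$, set
\[
t_j=\frac{3T}4-\frac T{4(j+1)},\quad\alpha_j=\frac45+\frac1{20(j+1)},\quad\alpha_j'=\frac{\alpha_j+\alpha_{j+1}}2,\quad\delta_j=(C_0\varepsilon)^{(3/2)^j}.
\]
We define controls $u_j$, supported in $(t_j,t_{j+1})\times\omega$, so that
\begin{equation}\label{induc}
\|U(t_j)\|_{(\alpha_j)}\leq\delta_j.
\end{equation}
This holds for $j=0$. Assume it for some $j$. All smallness conditions on $\varepsilon$ below are uniform in $j$, because $\log(1/\delta_j)$ grows geometrically.

Let $u_j$ steer the \emph{linear} system from $U(t_j)$ to $0$ on $(t_j,t_{j+1})$. By (\ref{cost}),
\[
\NN_{\alpha_j'}(u_j)\leq e^{C(j+1)^{160}}\delta_j\leq\delta_j^{9/10}.
\]
Therefore $\NN_{\alpha_j'}(\varepsilon v+u_0+\dots+u_j)\leq C\varepsilon^{9/10}\leq c_1$. Let $U$ now be the solution from rest with this total control. It is unchanged on $[0,t_j]$.

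Set $N=\delta_j^{-1/50}$. For small $\varepsilon$ we have $N^{\alpha_j'-\alpha_{j+1}}\geq2\lambda$. So Proposition~\ref{gevrey}, with exponent $\alpha_j'$, gives for all $t$
\begin{equation}\label{tail}
\sum_{|k|>N}e^{|k|^{\alpha_{j+1}}}\|U_k(t)\|_3\leq C\sum_{|k|>N}e^{-|k|^{4/5}}\leq\delta_j^2.
\end{equation}
Let $y(t)$ be the same sum over $|k|\leq N$. It is continuous and $y(t_j)\leq\delta_j$. On $[t_j,t_{j+1}]$, write
\[
U(t)=U_{lin}(t)+\int_{t_j}^te^{(t-t')A_0}\QQ(U(t'))\,\md t',
\]
where $U_{lin}$ is the linear solution with initial state $U(t_j)$ and control $u_j$. By (\ref{wiener}) and (\ref{tail}), as long as $y$ is small,
\[
y(t)\leq CN^4\delta_j^{9/10}+CN^{3/2}\sup_{[t_j,t]}\,(y+\delta_j^2)^2.
\]
By continuity, $y\leq2CN^4\delta_j^{9/10}$ on the whole interval. Since $U_{lin}(t_{j+1})=0$, only the quadratic term remains at the final time, and
\[
\|U(t_{j+1})\|_{(\alpha_{j+1})}\leq CN^{10}\delta_j^{9/5}+\delta_j^2\leq C\delta_j^{8/5}\leq\delta_{j+1}.
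\]
This proves (\ref{induc}) for all $j$.

\step{Third} conclusion.

Let $u_{ref}=\varepsilon v+\sum_ju_j$. Then $\NN_{4/5}(u_{ref})\leq C\varepsilon^{9/10}$, so $u_{ref}$ is smooth and tends to $0$ in $C^\infty$. Its support is a compact subset of $(\frac T4,\frac{3T}4]\times\omega$. Proposition~\ref{cauchy} gives a smooth solution $U_{ref}$ starting from rest, and (iii). By uniqueness, $U_{ref}$ satisfies (ii) and (\ref{induc}). Hence $U_{ref}(\frac{3T}4)=0$, and (i) follows from uniqueness again.\fin

\section{Proof of Theorem~\ref{main}}\label{S4}

We fix $\varepsilon$ so small that $U_{ref}$ is admissible and $|U_{ref}|_m+\sup_t\|u_{ref}\|_{H^m}<\varepsilon_*/2$. From now on, constants may depend on $\varepsilon$. We say that $U$ is \emph{close to} $U_{ref}$ if $|U-U_{ref}|_r$ is small enough, for $r$ large enough.

\subsection{Controllability of the linearized system}

The state reached from $0$ by the system $\partial_tW=AW+(0,\Pi v)$ is
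\[
\EE(U)v=\int_0^TS(T,t)\big(0,\Pi v(t)\big)\,\md t.
\]

\begin{prop}\label{control}
For $U$ close to $U_{ref}$, there is a linear map $\Gamma(U):X^\infty\to C^0([0,T],C^\infty)$ such that $\EE(U)\Gamma(U)Y=Y$ and
\[
\sup_t\|\Gamma(U)Y\|_{H^s}\leq C\tn Y_s\qquad\text{for }0\leq s\leq n-3.
\]
The controls $\Gamma(U)Y$ are supported in a fixed compact subset of $(0,T)\times\omega$.
\end{prop}

We fix $\chi\in C_c^\infty((0,T)\times\omega)$ such that $\chi(t,x)=\chi_0(x)$ for $t$ near $\frac T2$, with $\chi_0=1$ on $\omega'$. Property (ii) of the reference trajectory is used in the following lemma.

\begin{lemme}\label{smooth}
For $U$ close to $U_{ref}$ and $0\leq s\leq n-3$,
\[
\tn{S_\chi(T,0)Z}_{s+1/4}\leq C\Theta^{1/4}\tn Z_s.
\]
\end{lemme}

\pf{Lemma~\ref{smooth}}

\step{First} an escape function.

In this step $\eta=\eta_{ref}(\frac T2)$, and $\{f,f'\}=\partial_\xi f\cdot\partial_xf'-\partial_xf\cdot\partial_\xi f'$. The Hamiltonian flow $\phi_\sigma$ of $|\xi|_\eta$ is the unit speed geodesic flow. By (ii) and the compactness of the cosphere bundle, there are $l,c>0$ such that $\int_{-l}^l\chi_0^2\circ\phi_\sigma\,\md\sigma\geq c$ everywhere. Set
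\[
b=\frac1c\int_{-l}^l\int_0^\sigma\chi_0^2\circ\phi_{\sigma'}\,\md\sigma'\,\md\sigma.
\]
This function is smooth for $\xi\neq0$, homogeneous of degree $0$ and odd in $\xi$. It satisfies $\{|\xi|_\eta,b\}\geq1-C_1\chi_0^2$, with $C_1=2l/c$. Define
\[
q=|\xi|_\eta^{3/2}b,\qquad e=\tfrac14\{\log(\ell/\gamma),q\}-C_1\chi_0^2|\xi|_\eta^{1/2}.
\]
The symbol $q$ is odd of degree $\frac32$, and $e$ is even of degree $\frac12$. Since $\gamma\ell=\kappa|\xi|_\eta^3$, we have $\{\log(\gamma\ell),q\}=3|\xi|_\eta^{1/2}\{|\xi|_\eta,b\}$. Therefore
\begin{equation}\label{pos}
\tfrac12\{\ell,q\}-e\ell\geq\tfrac34\,\ell|\xi|_\eta^{1/2},\qquad\tfrac12\{\gamma,q\}+e\gamma\geq\big(\tfrac34-2C_1\chi_0^2\big)\gamma|\xi|_\eta^{1/2}.
\end{equation}
We keep $q$ and $e$ fixed. By continuity, (\ref{pos}) remains true with $\frac12$ in place of $\frac34$ for the symbols $\ell,\gamma$ of $U(t)$, if $U$ is close to $U_{ref}$ and $t$ lies in a small interval $I$ around $\frac T2$. We take $I$ such that $\chi=\chi_0$ on it.

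\step{Second} a multiplier estimate.

Let $\mathsf q$ be a real antisymmetric pseudodifferential operator with principal symbol $iq$, and $\mathsf e$ a real one with principal symbol $e$. For a smooth solution $W=(\zeta,\varphi)$ of $\partial_tW=A_\chi W+F$, set
\[
M(t)=\lag\zeta,(\mathsf q+\mathsf e)\varphi\rag,\qquad\text{so that }|M|\leq C\|W\|_0^2.
\]
The contribution of $L$ to $M'$ is
\[
\tfrac12\lag[K,\mathsf q]\zeta,\zeta\rag-\lag\zeta,\mathsf eK\zeta\rag+\tfrac12\lag[G,\mathsf q]\varphi,\varphi\rag+\lag G\varphi,\mathsf e\varphi\rag.
\]
The principal symbols of these quadratic forms in $\zeta$ and $\varphi$ are the left-hand sides of (\ref{pos}). By G\aa rding's inequality, on $I$ this contribution is at least
\[
c\|W\|_{1/4}^2-C\|\chi\varphi\|_{H^{3/4}}^2-C\|W\|_0^2.
\]
The transport terms contribute $\lag\zeta,[V\cdot\nabla,\mathsf q+\mathsf e]\varphi\rag=O(\|W\|_0^2)$. The terms coming from $a$, $\Pi$ and $F$ are $O(\|W\|_0^2+\|F\|_0^2)$. The damping term is bounded by $C\|\zeta\|_{H^{5/4}}\|\chi\varphi\|_{H^{3/4}}$, and we apply Young's inequality to it. Integrating on $I$ and using (\ref{energy}), we get
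\begin{equation}\label{kato}
\int_I\|W\|_{1/4}^2\,\md t\leq C\Big(\|W(0)\|_0^2+\int_0^T\|F\|_0^2\,\md t\Big).
\end{equation}

\step{Third} higher norms.

Let $W(t)=S_\chi(t,0)Z$ and $s=3j\leq n-3$. We apply (\ref{kato}) to $\PP^iW$ for $i\leq j$, and bound the sources by (\ref{comm}) and (\ref{propag}). With (\ref{equiv}) and $\tn\cdot_{1/4}\leq C\Theta^{1/4}\|\cdot\|_{1/4}$, this gives
\[
\int_I\tn{W(t)}_{s+1/4}^2\,\md t\leq C\Theta^{1/2}\tn Z_s^2.
\]
By (\ref{propag}), $\tn{W(T)}_{s+1/4}\leq C\tn{W(t)}_{s+1/4}$ for every $t\in I$. This proves the lemma for $s\in3\N$, and interpolation gives the other values.\fin

\pf{Proposition~\ref{control}}

\step{First} control up to a compact error.

Given $Z$, let $(\zeta,\varphi)(t)=-S_\chi(t,0)S(0,T)Z$ and $\Gamma_0(U)Z=-\chi|D|^{1/2}\chi\varphi$. By Duhamel's formula,
\[
\EE(U)\Gamma_0(U)=\mathrm{Id}+R_0(U),\qquad R_0(U)=-S_\chi(T,0)S(0,T).
\]
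By Lemma~\ref{smooth}, $R_0(U)$ is compact on $X^0$.

\step{Second} a correction of finite rank.

On $[0,\frac T4]$ the reference trajectory is at rest. So by (\ref{cost}), the system linearized around it reaches every pair of trigonometric polynomials with zero mean at time $\frac T4$. As $S(T,\frac T4)$ is an isomorphism, $\EE(U_{ref})$ maps $C_c^\infty((0,\frac T4)\times\omega)$ onto a dense subspace of $X^0$. We approximate $-R_0(U_{ref})$ by an operator of finite rank with values in this subspace. This gives a bounded operator $\Gamma_1:X^0\to C_c^\infty((0,\frac T4)\times\omega)$ of finite rank such that
\[
R(U):=R_0(U)+\EE(U)\Gamma_1\quad\text{satisfies}\quad\|R(U_{ref})\|_{\mathcal L(X^0)}\leq\tfrac12.
\]
By Lemma~\ref{smooth} and (\ref{propag}),
\begin{equation}\label{gain}
\tn{R(U)Z}_{s+1/4}\leq C\Theta^{1/4}\tn Z_s\qquad\text{for }0\leq s\leq n-3.
\end{equation}

\step{Third} inversion of $\mathrm{Id}+R(U)$.

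We claim that $\|Z\|_0\leq C\|Z+R(U)Z\|_0$ for $U$ close to $U_{ref}$. We use the classical argument of collective compactness. If the claim fails, there are $U_j\to U_{ref}$ in every norm $|\cdot|_n$ and unit vectors $Z_j\in X^0$ with $Z_j+R(U_j)Z_j\to0$. By (\ref{gain}), $R(U_j)Z_j$ is bounded in $X^{1/4}$. So, after extraction, $Z_j$ converges in $X^0$ to a unit vector $Z$. By Duhamel's formula and (\ref{propag}), $R(U_j)\to R(U_{ref})$ on smooth states, hence strongly on $X^0$. Thus $Z+R(U_{ref})Z=0$, which is impossible.

By the Fredholm alternative, $\mathrm{Id}+R(U)$ is invertible on $X^0$, with a uniform bound. Let $Y\in X^\infty$ and $Z=(\mathrm{Id}+R(U))^{-1}Y$. The identity $Z=Y-R(U)Z$ and (\ref{gain}), with $n$ arbitrary, show that $Z\in X^\infty$. Moreover,
\[
\tn Z_{s+1/4}\leq\tn Y_{s+1/4}+C\Theta^{1/4}\tn Z_s\leq\tn Y_{s+1/4}+\tfrac12\tn Z_{s+1/4}+C\Theta^{s+1/4}\|Z\|_0.
\]
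Since $\|Z\|_0\leq C\|Y\|_0$, it follows that $\tn Z_s\leq C\tn Y_s$ for $0\leq s\leq n-3$. We set
\[
\Gamma(U)=(\Gamma_0(U)+\Gamma_1)(\mathrm{Id}+R(U))^{-1}.
\]
The required estimate follows from (\ref{propag}).\fin

\subsection{Controllability of the nonlinear system}

\pf{Theorem~\ref{main}} Let $\chi_1\in C_c^\infty((0,T)\times\omega)$ be equal to $1$ on the compact set of Proposition~\ref{control}. For $U\in C^1([0,T],X^\infty)$ close to $U_{ref}$ and $v\in C^0([0,T],C^\infty)$, define
\[
\Phi(U,v)=\Big(\partial_tU-\XX(U)-\big(0,\Pi(u_{ref}+\chi_1v)\big),\ U(0),\ U(T)\Big).
\]
By Theorem~\ref{ref}, $\Phi(U_{ref},0)=0$. The bounds on $\Phi$ and $\Phi'$ required by Proposition~\ref{NM} hold as in the proof of Proposition~\ref{cauchy}.

We construct a right inverse of $\Phi'(U,v)$. Given $(F,Y_0,Y_f)$, let $W_1$ solve $\partial_tW_1=AW_1+\TT F$ with $W_1(0)=\TT(0)Y_0$. Set
\[
\tilde v=\Gamma(U)\big(\TT(T)Y_f-W_1(T)\big).
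\]
Let $W_2$ solve $\partial_tW_2=AW_2+(0,\Pi\tilde v)$ with $W_2(0)=0$, and let $\tilde U=\TT^{-1}(W_1+W_2)$. The operator $\TT$ fixes $(0,\Pi\tilde v)$, and $\chi_1\tilde v=\tilde v$. So (\ref{good}) gives
\[
\Phi'(U,v)(\tilde U,\tilde v)=(F,Y_0,Y_f).
\]
To bound the norm of index $s$ of $(\tilde U,\tilde v)$, we use Lemma~\ref{tame}, (\ref{propag}) and Proposition~\ref{control} with $n\in[s+6,s+9)$, and we read $\partial_t\tilde U$ from the equation. This gives the second estimate in (\ref{NM1}), for all $r$ large enough.

We take $r\geq m$ and apply Proposition~\ref{NM} with $y=(0,U_0,U_f)$. This proves the theorem, with $s=25r$ and $u=u_{ref}+\chi_1v$.\fin

\section{Non controllability with a linear cost}\label{S5}

\pf{Theorem~\ref{neg}} By assumption, there are a primitive vector $k\in\Z^2$ and a nonzero real function $\theta\in C^\infty(\R/2\pi\Z)$ such that the support of $\theta(k^\perp\cdot x)$ does not meet $\overline\omega$. For a large integer $N$, let
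\[
f_N(t)=e^{it\nu(D)}\big(\theta(k^\perp\cdot x)e^{iNk\cdot x}\big)=e^{iNk\cdot x}\sum_{j\in\Z}\theta_j\,e^{it\nu(Nk+jk^\perp)}e^{ijk^\perp\cdot x},
\]
where the $\theta_j$ are the Fourier coefficients of $\theta$. Inserting a smooth cutoff at $|j|\sim N^{1/4}$ changes the sum by $O(N^{-\infty})$. On the support of this cutoff, the derivative of order $l\geq1$ of $j\mapsto\nu(Nk+jk^\perp)$ is $O(N^{-l/4})$. Summation by parts shows that the convolution kernel of the truncated multiplier is $O(N^{-\infty})$ away from the origin. Hence $f_N=O(N^{-\infty})$ uniformly on $[0,T]\times\omega$.

Take $U_0=\big(0,N^{-p}\theta(k^\perp\cdot x)\cos(Nk\cdot x)\big)$, so that $\|U_0\|_s\leq CN^{s+\frac12-p}$. Assume that a solution as in the statement exists. By (\ref{lin0}) and (\ref{series}),
\[
\frac{\md}{\md t}\lag z_+,f_N\rag=\lag u,f_N\rag+O(\|U\|_3^2).
\]
Moreover $\lag z_+,f_N\rag$ equals $cN^{-p}$ at $t=0$, with $c>0$, and vanishes at $t=T$. Therefore
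\[
cN^{-p}\leq O(N^{-\infty})+CN^{2\beta(s+\frac12-p)}.
\]
If $(2\beta-1)p>2\beta(s+\frac12)$, this is false for all large $N$.\fin

\section{Conclusion, open problems and perspectives}

The geometric control condition is not needed for the small-time local exact controllability of three-dimensional gravity-capillary waves. An arbitrarily small deformation of the surface, created and then removed by the control, frees the trapped rays. By Theorem~\ref{neg}, the price is a cost that is not linear.

Our proof loses derivatives between the data and the control, and we do not know whether this loss can be removed. It also gives no explicit value of $\delta$, because of the compactness arguments in Section~\ref{S4}; the true size of the cost remains to be found. Finally, Propositions~\ref{geo} and \ref{moment} use the geometry and the arithmetic of $\T^2$. It would be interesting to know whether a curved surface can also free the bouncing rays of a tank with walls.

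\appendix
\section{Moment problems}\label{AppA}

Let $\Lambda=\{(\pm\nu(k),k)\,;\,k\in\Z^2\setminus\{0\}\}$. For $p=(\vartheta,k)\in\Lambda$ we have $[p]=|k|$. For a sequence $d=(d_p)_{p\in\Lambda}$, let $|d|_\alpha=\sum_pe^{[p]^\alpha}|d_p|$.

\begin{prop}\label{moment}
There exist $C>0$ and a compact set $\omega_0\subset\omega$ with the following property. Let $\tau\in(0,1]$ and $\frac45\leq\alpha'<\alpha\leq\frac9{10}$. If $|d|_\alpha<\infty$ and $d_{-p}=\overline{d_p}$, there is a smooth real function $u$, compactly supported in $(0,\tau)\times\omega_0$, such that
\[
\hat u(p)=d_p\quad\text{for all }p\in\Lambda,\qquad\NN_{\alpha'}(u)\leq\exp\big(C(\tau(\alpha-\alpha'))^{-40}\big)|d|_\alpha.
\]
\end{prop}

\pf{Proposition~\ref{moment}} Let $N=C_2\tau^{-26}$, where $C_2$ is a large constant. For $p=(\vartheta,k)\in\Lambda$, set $R=R_p=|k|^{3/4}$ if $|k|\geq N$, and $R=R_p=N^{3/2}$ otherwise. We write $y=(y_0,y')\in\R\times\Z^2$. For $|k|\geq1$, $\nu(k)$ is comparable to $|k|^{3/2}$ and its radial derivative to $|k|^{1/2}$.

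\step{First} removing the nearby frequencies.

We construct a polynomial $Q_p$ such that $Q_p(p'-p)=0$ for all $p'=(\vartheta',k')\in\Lambda$ with $0<|p'-p|\leq R$. It is a product of at most $CR^{5/6}$ factors $1-l(y)$, where each $l$ is a linear form of norm at most $CR$.

If $|k|<N$, these points satisfy $\nu(k')\leq CN^{3/2}$, hence $|k'|\leq CN=CR^{2/3}$. We take the factors $1-y_i'/j$, for $i=1,2$ and $0<|j|\leq(C+1)N$, and the factor $1+y_0/(2\vartheta)$.

If $|k|\geq N$, then $\nu(k)>R$, so $\vartheta'$ has the sign of $\vartheta$ and $m=k'-k\neq0$. We have $|m|\leq R$ and $\big||k'|-|k|\big|\leq CR|k|^{-1/2}$. As $|k|=R^{4/3}$, with $e=k/|k|$ this gives
\begin{equation}\label{quadr}
\big|2k\cdot m+|m|^2\big|\leq CR^{5/3},\qquad|m\cdot e|\leq CR^{2/3}.
\end{equation}
By Minkowski's convex body theorem, there is a primitive $v\in\Z^2$ with $|v\cdot e|\leq R^{1/6}$ and $|v\cdot e^\perp|\leq R^{-1/6}$. Then $|v\cdot m|\leq CR^{5/6}$. The factors $1-v\cdot y'/j$, for $0<|j|\leq CR^{5/6}$, remove all the points with $v\cdot m\neq0$.

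The remaining points have $m=jv^\perp$ with $j\in\Z\setminus\{0\}$. For them, (\ref{quadr}) bounds by $CR^{5/3}$ a quadratic polynomial in $j$ whose leading coefficient is at least $1$. So there are at most $CR^{5/6}$ of them. We remove each one with the factor $1-m\cdot y'/|m|^2$.

\step{Second} an almost biorthogonal family.

Fix a Gevrey function $\theta\in C_c^\infty((0,1)\times\omega)$ with $\hat\theta(0)=1$ and $|\hat\theta(y)|\leq Ce^{-|y|^{19/20}}$. Define $q_p$ by
\[
\hat q_p(p+y)=Q_p(y)\,\hat\theta(\tau y_0,y').
\]
Then $\hat q_p(p)=1$, and the support of $q_p$ is contained in that of $\theta(t/\tau,x)$. We have $\log|Q_p(y)|\leq C\varrho^{5/6}\log\varrho$, with $\varrho=\max(R,|y|)$. Since $R\geq N^{3/4}\geq C_2^{3/4}\tau^{-19}$, for $C_2$ large we obtain
\begin{equation}\label{decay}
|\hat q_p(p+y)|\leq e^{-2|y|^{9/10}}\ \text{ if }|y|\geq R,\qquad|\hat q_p(p+y)|\leq e^{3R-2|y|^{9/10}}\ \text{ for all }y.
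\end{equation}

\step{Third} conclusion.

Consider the map $c\mapsto\big(\sum_pc_p\hat q_p(p')\big)_{p'\in\Lambda}$. For the norm $|\cdot|_\alpha$, its distance to the identity is at most
\[
\sup_p\sum_{|p'-p|>R_p}\exp\big([p'-p]^\alpha-2|p'-p|^{9/10}\big).
\]
We have $[y]\leq|y|$ for $|y|\geq1$, and $\Lambda$ has two points above each $k'$. So this distance is at most $\frac12$ for $C_2$ large. Hence there is $c$, with $|c|_\alpha\leq2|d|_\alpha$, such that $u=\sum_pc_pq_p$ solves the moment problem. By the symmetry of $d$, so does its real part.

By (\ref{decay}), $\NN_{\alpha'}(q_p)\leq C\exp(|k|^{\alpha'}+3|k|^{3/4}+3N^{3/2})$. Finally, $|k|^\alpha-|k|^{\alpha'}\geq(\alpha-\alpha')|k|^{4/5}\log|k|$, so that
\[
|k|^{\alpha'}+3|k|^{3/4}\leq|k|^\alpha+C(\alpha-\alpha')^{-15}.
\]
Since $N^{3/2}=C\tau^{-39}$, the estimate follows.\fin

\section{An inverse mapping theorem}\label{AppB}

The following version of the Nash--Moser theorem is close to that of Saint Raymond \cite{SR}. Let $E$ and $F$ be Fr\'echet spaces with increasing norms $\|\cdot\|_n$ and completions $E_n$, $F_n$. Assume that there are linear maps $S_\theta:E_0\to E$, for $\theta\geq1$, such that for $n\geq m$
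\[
\|S_\theta x\|_n\leq C_n\theta^{n-m}\|x\|_m,\qquad\|x-S_\theta x\|_m\leq C_n\theta^{m-n}\|x\|_n.
\]
These bounds imply $\|x\|_n^2\leq C_n\|x\|_0\|x\|_{2n}$.

\begin{prop}\label{NM}
Let $r\geq1$, $x_*\in E$, and let $\Phi$ map a ball $\{x\in E\,;\,\|x-x_*\|_{2r}<\epsilon_0\}$ into $F$. Assume that there are linear maps $\Phi'(x):E\to F$ and $\Psi(x):F\to E$, with $\Phi'(x)\Psi(x)=\mathrm{Id}$, such that for $x$ and $x+v$ in the ball and for all $n$,
\begin{gather}
\|\Phi(x)\|_n\leq C_n(1+\|x\|_{n+r}),\qquad\|\Psi(x)y\|_n\leq C_n\big(\|y\|_{n+r}+\|x\|_{n+r}\|y\|_r\big),\label{NM1}\\
\|\Phi'(x)v\|_r\leq C\|v\|_{2r},\qquad\|\Phi(x+v)-\Phi(x)-\Phi'(x)v\|_r\leq C\|v\|_{2r}^2.\label{NM2}
\end{gather}
Then for every $\epsilon>0$ there is $\delta>0$ such that, if $y\in F_{25r}$ and $\|y-\Phi(x_*)\|_{25r}<\delta$, there is $x\in E_{2r}$ with $\|x-x_*\|_{2r}<\epsilon$ and $\Phi(x)=y$, where $\Phi$ is extended by continuity. If $y\in F$, then $x\in E$.
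\end{prop}

\pf{Proposition~\ref{NM}} Let $\theta_0\geq2$ be large, $\theta_{j+1}=\theta_j^{3/2}$ and $\delta=\theta_0^{-10r}$. Starting from $x_0=x_*$, set
\[
e_j=y-\Phi(x_j),\qquad v_j=\Psi(x_j)e_j,\qquad x_{j+1}=x_j+S_{\theta_j}v_j,
\]
where $\Psi(x_j)$ is extended by continuity. We prove by induction that $\|e_j\|_r\leq\theta_j^{-10r}$. As long as this holds, $\|v_j\|_0\leq C\theta_j^{-10r}$ and $\|S_{\theta_j}v_j\|_{2r}\leq C\theta_j^{-8r}$. So the iterates stay within $C\theta_0^{-8r}$ of $x_*$ in $E_{2r}$.

Let $n\geq2r$ be such that $y\in F_n$, and let $a_j=1+\|x_j\|_n+\|y\|_n$. By (\ref{NM1}), $\|v_j\|_{n-2r}\leq C_na_j$, and so $a_{j+1}\leq C_n\theta_j^{2r}a_j$. Since $\prod_{i<j}\theta_i\leq\theta_j^2$, we get $a_j\leq C_n'\theta_j^{5r}a_0$, with $C_n'$ independent of $\theta_0$. Taking $n=25r$ and using (\ref{NM2}),
\[
\|e_{j+1}\|_r\leq C\|v_j-S_{\theta_j}v_j\|_{2r}+C\|S_{\theta_j}v_j\|_{2r}^2\leq C\theta_j^{-16r}\leq\theta_{j+1}^{-10r}
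\]
for $\theta_0$ large. This closes the induction, and $x_j$ converges in $E_{2r}$ to a solution.

If $y\in F$, then $\|S_{\theta_j}v_j\|_{2n}\leq C(n,y)\theta_j^{7r}$ for every $n$. Interpolation with the bound in $E_0$ gives $\|S_{\theta_j}v_j\|_n\leq C(n,y)\theta_j^{-3r/2}$. So $x_j$ converges in $E$.\fin

\begin{thebibliography}{99}
\bibitem{Ala} T. Alazard. Stabilization of the water-wave equations with surface tension. \emph{Ann. PDE} 3, 2017.
\bibitem{ABH} T. Alazard, P. Baldi, D. Han-Kwan. Control of water waves. \emph{J. Eur. Math. Soc.} 20:657--745, 2018.
\bibitem{AMW} T. Alazard, J. L. Marzuola, J. Wang. Damping for fractional wave equations and applications to water waves. arXiv:2308.09288.
\bibitem{AM} T. Alazard, G. M\'etivier. Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves. \emph{Comm. Partial Differential Equations} 34, 2009.
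\bibitem{Alo} L. Aloui. Smoothing effect for regularized Schr\"odinger equation on compact manifolds. \emph{Collect. Math.} 59, 2008.
\bibitem{BMV} M. Berti, A. Maspero, P. Ventura. On the analyticity of the Dirichlet--Neumann operator and Stokes waves. \emph{Rend. Lincei Mat. Appl.} 33, 2022.
\bibitem{Cor02} J.-M. Coron. Local controllability of a 1-D tank containing a fluid modeled by the shallow water equations. \emph{ESAIM Control Optim. Calc. Var.} 8, 2002.
\bibitem{Cor} J.-M. Coron. \emph{Control and Nonlinearity}. Amer. Math. Soc., 2007.
\bibitem{DZ} Q. Ding, J.-C. Zhao. Stabilization of gravity-capillary water waves with constant vorticity. arXiv:2611.02570.
\bibitem{Doi} S. Doi. Smoothing effects of Schr\"odinger evolution groups on Riemannian manifolds. \emph{Duke Math. J.} 82, 1996.
\bibitem{HP} E. Haus, S. Pasquali. Controllability for 2D water waves: effects of bottom topography and constant vorticity. arXiv:2609.09014.
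\bibitem{Kah} J.-P. Kahane. Pseudo-p\'eriodicit\'e et s\'eries de Fourier lacunaires. \emph{Ann. Sci. \'Ecole Norm. Sup.} 79, 1962.
\bibitem{Lan05} D. Lannes. Well-posedness of the water-waves equations. \emph{J. Amer. Math. Soc.} 18, 2005.
\bibitem{Lan13} D. Lannes. \emph{The Water Waves Problem}. Amer. Math. Soc., 2013.
\bibitem{LR} G. Lebeau, L. Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20, 1995.
\bibitem{MR} F. Maci\`a, G. Rivi\`ere. Two-microlocal regularity of quasimodes on the torus. \emph{Anal. PDE} 11, 2018.
\bibitem{Mor} M. Morancey. Simultaneous local exact controllability of 1D bilinear Schr\"odinger equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31, 2014.
\bibitem{Reid} R. M. Reid. Control time for gravity-capillary waves on water. \emph{SIAM J. Control Optim.} 33, 1995.
\bibitem{RT} F. Rousset, N. Tzvetkov. Transverse instability of the line solitary water-waves. \emph{Invent. Math.} 184, 2011.
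\bibitem{SR} X. Saint Raymond. A simple Nash--Moser implicit function theorem. \emph{Enseign. Math.} 35, 1989.
\bibitem{WY} L. Wan, J. Yang. Exact controllability of two-dimensional hydroelastic waves. arXiv:2603.01646.
\bibitem{Zhu} H. Zhu. Control of three dimensional water waves. \emph{Arch. Ration. Mech. Anal.} 236, 2020. arXiv:1712.06130.
\end{thebibliography}

\end{document}
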